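\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\tpi}{\tilde{\pi}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\uZ}{\mathbf{Z}}
\newcommand{\et}{\quad\text{and}\quad}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Zeros of Goss $L$-functions]
{Algebraic independence of the zeros of\\ Goss $L$-functions at positive integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
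\subjclass[2020]{Primary 11J93; Secondary 11M38, 11J85}

\begin{abstract}
We prove that, for a primitive Dirichlet character $\chi$ of $\bF_q[\theta]$
and an integer $n\ge1$, the zeros of the entire function
$\sum_a\chi(a)a^{-n}z^{\deg a}$ are simple and algebraically independent
over $\bF_q(\theta)$. The independence persists when $\chi$ and $n$ vary,
with $n$ prime to the characteristic. This is a counterpart of the
conjectured simplicity and independence of the zeros of classical Dirichlet
$L$-functions. It follows from a sharp inequality of Schanuel type, valid at
transcendental points as well as algebraic ones.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $q$ be a power of a prime $p$, let $A=\bF_q[\theta]$ and
$K=\bF_q(\theta)$, and let $\Ci$ be the completion of an algebraic closure
of $\bF_q((1/\theta))$. For a Dirichlet character $\chi$ of $A$ with values
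in $\Ci$ and an integer $n$, the restriction of the $L$-function of Goss
\cite[Chapter 8]{Go1} to the exponent $n$ is, up to a change of variable, the
entire function
\[
 L(z,\chi,n)=\sum_{a\in A\ \mathrm{monic}}\frac{\chi(a)}{a^n}\,z^{\deg a}
 \qquad (z\in\Ci).
\]
The trivial character, which we count as primitive, gives the Carlitz--Goss
zeta function. Our subject is the arithmetic nature of the zeros of these
functions. In the classical setting, the non-real zeros of primitive
Dirichlet $L$-functions are expected to be simple, and their positive
ordinates to be linearly independent over $\mathbb{Q}$ (see \cite{RS}).
Here, for $n\le0$, the series is a polynomial and its zeros are algebraic
over $K$. The result below shows that for $n\ge1$ they are as independent as
they can be. We write $\tpi$ for the Carlitz period, and $\partial^jL(z)$ for
the coefficient of $u^j$ in $L(z+u)$.

\begin{thm}
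\label{intro:thm}
Let $h\ge1$ be an integer and let $(z_i,\chi_i,n_i)$, $1\le i\le m$, be
distinct triples in which $z_i\in\Ci\setminus\{0,1\}$, $\chi_i$ is primitive
and $n_i$ is a positive integer prime to $p$. Then the field generated over
$K$ by
\begin{equation}
\label{intro:eq:numbers}
 \tpi,\quad z_i,\quad \partial^jL(z_i,\chi_i,n_i)
 \qquad(1\le i\le m,\ 0\le j<h)
\end{equation}
has transcendence degree at least $mh+1$ over $K$.
\end{thm}

Earlier work on the transcendence of these functions concerns their values
at $z=1$. Yu \cite{Yu} proved that the zeta values are transcendental, Chang
and Yu \cite{CY} found all their algebraic relations, and Lutes and
Papanikolas \cite{LP} treated Dirichlet characters for $n=1$. Other algebraic
points $z_i$ are within reach of Mahler's method in characteristic $p$, as
developed by Becker \cite{Be}, Denis \cite{De} and Fernandes \cite{Fe}. The
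novelty of Theorem \ref{intro:thm} is that the $z_i$ are arbitrary, so that
it applies to zeros.

\begin{cor}
\label{intro:cor1}
For each primitive $\chi$ and each $n\ge1$, the function $L(z,\chi,n)$ has
infinitely many zeros, and they are simple and algebraically independent over
$K$. The functions with $p\nmid n$ pairwise have no common zero, and all of
their zeros, together with $\tpi$, are algebraically independent over $K$.
\end{cor}

To deduce this, suppose first that $p\nmid n$. Neither $0$ nor $1$ is a zero,
since $|L(z,\chi,n)-1|<1$ for $|z|\le1$. The theorem with $h=1$, applied to
zeros, gives the second sentence of the corollary. With $m=1$ and $h=2$, it
excludes a multiple zero. Applied to $z_1=\theta$, it shows that
$L(z,\chi,n)$ is not a polynomial, so there are infinitely many zeros. The
remaining values of $n$ are covered by the identity
\begin{equation}
\label{intro:eq:frob}
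 L(z^p,\chi^p,pn)=L(z,\chi,n)^p.
\end{equation}

The functions of Goss are in fact defined for each exponent $y\in\bZ_p$, by
\[
 L^*(z,\chi,y)=\sum_{a\ \mathrm{monic}}\chi(a)\,
 (a\theta^{-\deg a})^{-y}z^{\deg a},
\]
so that $L^*(z,\chi,n)=L(\theta^nz,\chi,n)$. In \cite{Go2}, he proposed
analogues of the generalized Riemann hypothesis and of the simplicity
conjecture in this setting. For the trivial character, the zeros are simple
for every $y$, by work of Wan \cite{Wa}, Diaz-Vargas \cite{DV} and Sheats
\cite{Sh} on Newton polygons (see \cite{KU} for zeta functions of other
curves). We know of no earlier proof of simplicity for general characters at
$y=n$, nor of any result on the algebraic independence of zeros. Corollary
\ref{intro:cor1} also yields both properties for generic exponents.

\begin{cor}
\label{intro:cor2}
For all $y$ outside a meagre subset of\/ $\bZ_p$, and for each primitive
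$\chi$, the zeros of $L^*(z,\chi,y)$ are simple and algebraically independent
over $K$.
\end{cor}

Indeed, fix $\chi$, a non-zero polynomial $Q\in K[U_1,\dots,U_m]$, and a
closed disc about $0$ whose radius is not in $|\Ci^*|$. On this disc,
$L^*(z,\chi,y)$ depends continuously on $y$ for the supremum norm
\cite[Chapter 8]{Go1}. So the number of its zeros there, listed with
multiplicity, is locally constant, and the zeros vary continuously. The
exponents $y$ for which $Q$ vanishes at some $m$ members of the list
therefore form a closed set. This set contains no positive integer, hence it
is nowhere dense. Countably many such sets account for all algebraic
relations and, through $Q=U_1-U_2$, for all multiple zeros.

The bound of Theorem \ref{intro:thm} is attained when the $z_i$ are
algebraic, and none of its hypotheses can be omitted. The point $z=1$ is
excluded because the zeta value at $n=q-1$ lies in $K\tpi^{q-1}$, and the
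multiples of $p$ because of \eqref{intro:eq:frob}. An imprimitive character
may contribute an Euler factor, whose zeros are algebraic.

The proof starts from a formula of Anderson and Thakur \cite{AT} and of
Angl\`es, Pellarin and Tavares Ribeiro \cite{APT}. Following an idea of Denis
\cite{De}, we read it as saying that $L(z,\chi,n)$ is a value of a Mahler
function. The number $z$ then occurs in the \emph{coefficients} of the Mahler
equation, and no Liouville inequality is available for it. Three ingredients
overcome this and complete the argument. The first, in Section
\ref{sec:not}, uses all places of $K$ to show that the Mahler function is
irrational for every $z\ne0$. The second, in Section \ref{sec:mult}, is a
multiplicity estimate which is uniform in $z$. The third, in Section
\ref{sec:cons}, is the substitute for Liouville's inequality: the valuations
of the polynomials of bounded degree in given numbers always leave a long
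gap, at a moderate distance from the origin. Our method does not reach a
prescribed exponent $y\in\bZ_p\setminus\bZ$. We do not know whether Corollary
\ref{intro:cor2} holds for all of these.

\section{Notation and preliminary remarks}
\label{sec:not}

Let $\bF$ be the algebraic closure of $\bF_q$ in $\Ci$ and let $v$ be the
valuation of $\Ci$ with $v(\theta)=-1$. For a polynomial $P$ over $\Ci$, we
denote by $v(P)$ the least valuation of its coefficients. Non-zero elements
of $\Ci$ with distinct valuations are linearly independent over $\bF$.

We use two variables $Y$ and $Z$. The derivatives $\partial^j$ refer to $Z$,
and degrees refer to $Y$ unless stated otherwise. The substitution
$Y\mapsto Y^q$ is denoted by $\sigma$. It fixes $Z$ and all elements of
$\Ci$, including $\theta$. For $R\in\Ci(Y)$ and $y\in\Ci$, we have
\begin{equation}
\label{not:eq:ord}
 \ord_y(\sigma R)=q\,\ord_{y^q}(R).
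\end{equation}

Fix a primitive character $\chi$ and an integer $n\ge1$. The order of $\chi$
is prime to $p$, so its conductor is squarefree. Thus $\chi(a)$ is a product
of factors $a(c)^{\epsilon}$, one for each prime $\gp$ of the conductor,
where $c\in\bF$ is a root of $\gp$ and $0<\epsilon<q^{\deg\gp}-1$. Expanding
each $\epsilon$ in base $q$, we obtain $\chi(a)=a(t_1)\cdots a(t_s)$ with
$t_1,\dots,t_s\in\bF$. We put
\[
 \varphi=\prod_{l=1}^s(t_l-Y),\qquad
 \Phi=\frac{\varphi}{(\theta-Y^q)^n},\qquad
 \Phi_k=\Phi\cdot\sigma\Phi\cdots\sigma^{k-1}\Phi .
\]
The zeros of $\varphi$ have order at most $q-1$. If $\gp$ is any monic prime
of $A$, of degree $e$, and if $c$ is a root of $\gp$, then
\begin{equation}
\label{not:eq:char}
 \epsilon_\chi(c):=\sum_{j=0}^{e-1}q^j\ord_{c^{q^j}}(\varphi)<q^e-1
 \et
 \Phi_e(c)=\frac{\chi(\gp)}{\gp^n}.
\end{equation}
The integers $\epsilon_\chi(c)$ determine $\chi$.

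Write $L(Z)=L(Z,\chi,n)=\sum_dS_dZ^d$. We need the following known fact:
there exist a non-zero $\gamma\in\bF[\theta]$ and a polynomial
$H\in\bF[\theta,Z,Y]$ such that
\begin{equation}
\label{not:eq:polylog}
 \gamma L(Z)=\sum_{k\ge0}Z^k\,\Phi_k(\theta)\,H(Z,\theta^{q^k})
 \qquad\text{in } \bF(\theta)[[Z]].
\end{equation}
For $s=0$, this is the formula for power sums of \cite[\S3.7]{AT}. For
$s\ge1$, it is the polylogarithm formula of \cite[\S6]{APT}. There
$t_1,\dots,t_s$ are indeterminates, $H$ is a polynomial in them as well, and
$\gamma$ is a product of a non-zero element of $A$ and of factors
$t_l-\theta^{q^j}$. So the $t_l$ may be specialized in $\bF$.

We now define $s_d\in\bF(\theta,Y)$ by
\[
 f(Z,Y)=\sum_{k\ge0}Z^k\,\Phi_k(Y)\,H(Z,Y^{q^k})=\sum_{d\ge0}s_d(Y)Z^d.
\]
The finite poles of $s_d$ lie among the points $\theta^{1/q^j}$ with
$j\ge1$, and we have
\begin{equation}
\label{not:eq:mahler}
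 f=H+Z\,\Phi\,\sigma f \et s_d(\theta)=\gamma S_d .
\end{equation}
If $d_0$ is the degree of $H$ in $Z$, it follows that
$s_{d_0+k}=\Phi_k\,\sigma^ks_{d_0}$ for $k\ge0$. Put
$\delta=\deg\Phi/(q-1)$.

\begin{lemma}
\label{not:lemma1}
\textup{(i)} There exists $\lambda<0$ such that
$\deg s_{d_0+k}\le\lambda q^k-\delta$ for all $k\ge0$.

\textup{(ii)} For a suitable integer $c_0$, we have
$Y^{-c_0}f\in\bF[\theta,Z][[1/Y]]$, and the coefficient of $Y^{-j}$ in this
series has degree $O(j+1)$ in $\theta$ and $O(\log(j+2))$ in $Z$.

\textup{(iii)} Let $z\in\Ci^*$ and $j\ge0$. For all large $k$, the series
$\partial^jf(z,Y)$ converges at $Y=\theta^{q^k}$ to an element of
$\bF(\theta,z,L(z),\dots,\partial^jL(z))$.
\end{lemma}

\begin{proof}
For (i) we may assume $s_{d_0}\ne0$. With $\lambda=\deg s_{d_0}+\delta$, the
inequality is then an equality. As $v(\Phi_k(\theta))=-\delta(q^k-1)$, we
also have $v(S_{d_0+k})=-\lambda q^k+O(1)$ for large $k$. Since
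$v(S_d)\ge nd$, this forces $\lambda<0$.

Up to a power of $Y$, each $\Phi_k$ lies in $\bF[[1/Y,\theta/Y]]$. Hence the
coefficient of $Y^{\deg s_d-i}$ in $s_d$ is a polynomial in $\theta$ of
degree at most $i+O(1)$, uniformly in $d$. By (i), the degrees of the $s_d$
are bounded above, and only the indices $d=O(\log(j+2))$ contribute to the
coefficient in (ii). This proves (ii).

The same bounds show that, for large $k$, the double series in $Z$ and $1/Y$
converges at $(z,\theta^{q^k})$, and so do its derivatives. Iterating
\eqref{not:eq:mahler}, we find that
$\gamma L(Z)-Z^k\Phi_k(\theta)f(Z,\theta^{q^k})$ lies in $\bF(\theta)[Z]$.
This gives (iii).
\end{proof}

\begin{lemma}
\label{not:lemma2}
For each $z\in\Ci^*$, the series $f(z,Y)\in\Ci((1/Y))$ is not a rational
function.
\end{lemma}

\begin{proof}
Suppose that $g=f(z,Y)$ is rational. It is then rational over the field
$E=\bF(\theta,z)$, which contains its coefficients. If $g$ has a pole of
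order $o$ at $y\in\Ci$, then \eqref{not:eq:ord} and \eqref{not:eq:mahler}
show that it has a pole at $y^{1/q}$, of order at least
$qo-\ord_{y^{1/q}}(\varphi)\ge o$. The poles being finite in number, the
sequence $y^{1/q^j}$ is periodic and the orders along it are constant. This
forces $\varphi$ to vanish to order $q-1$ on a whole Frobenius orbit in
$\bF$, against \eqref{not:eq:char}. So $g$ is a polynomial. As $\Phi$ has a
pole at $\theta^{1/q}$, we deduce from \eqref{not:eq:mahler} that
$g(\theta)=0$.

Put $g_1=g-\sum_{d<d_0}z^ds_d$. This function has degree at most
$\lambda-\delta$, its finite poles lie among the $\theta^{1/q^j}$ with
$j\ge1$, and it satisfies $g_1=z^{d_0}s_{d_0}+z\Phi\sigma g_1$. Iterating
this relation and evaluating at $\theta$, we obtain
\begin{equation}
\label{not:eq:tail}
 -\gamma\sum_{d<d_0+k}S_dz^d=R_k,
 \quad\text{where}\quad
 R_k=z^k\,\Phi_k(\theta)\,g_1(\theta^{q^k}).
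\end{equation}
If $z\notin\bF$, choose a discrete valuation $w$ of $E$, trivial on $\bF$,
with $w(z)>0$. If $z\in\bF$, take $w=v$. There are three cases.

If $w(\theta)<0$, normalize $w(\theta)=-1$. Then
$w(R_k)\ge-\lambda q^k-O(1)$ tends to infinity, whereas the sum in
\eqref{not:eq:tail} is a unit for $w$.

If $w$ is trivial on $\bF(\theta)$, then $w(R_k)\ge kw(z)-O(1)$ also tends to
infinity, and the sum is again a unit.

Otherwise $w(z)>0$ and $w(\theta-c)>0$ for some $c\in\bF$. Let $\gp\in A$ be
the minimal polynomial of $c$, let $e$ be its degree, and let $k$ tend to
infinity through multiples of $e$. Then $R_{k+e}-\chi(\gp)\gp^{-n}z^eR_k$
equals
\[
 z^{k+e}\,\Phi_k(\theta)
 \Big(\Phi_e(\theta^{q^k})\,g_1(\theta^{q^{k+e}})
      -\chi(\gp)\gp^{-n}g_1(\theta^{q^k})\Big).
\]
We have $\theta^{q^k}=c+(\theta-c)^{q^k}$, and both $\Phi_e$ and $g_1$ are
regular at $c$. By \eqref{not:eq:char}, the last factor therefore has
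valuation at least $q^kw(\theta-c)-O(1)$. Since $w(\Phi_k(\theta))\ge-O(k)$,
the whole expression tends to $0$. On the other hand, by \eqref{not:eq:tail},
it is $-\gamma$ times the sum of $\chi(a)a^{-n}z^{\deg a}$ over the monic $a$
prime to $\gp$ of degree less than $d_0+k+e$. That sum is a unit. So each
case is contradictory.
\end{proof}

\section{Functional independence}
\label{sec:indep}

Let the triples $(z_i,\chi_i,n_i)$ be as in Theorem \ref{intro:thm}, and
attach $\varphi_i$, $\Phi_{(i)}$, $H_i$ and $f_i$ to $(\chi_i,n_i)$ as above.
We work in $\Ci((T))$, where $T^{q-1}=-1/Y$, and extend $\sigma$ by
$\sigma T=T^q$. The series
\[
 \Omega=T^q\prod_{j\ge1}(1-\theta Y^{-q^j})
 \et
 \omega_i=T^{-\deg\varphi_i}
   \prod_{j\ge0}\sigma^j\Big(\frac{(-Y)^{\deg\varphi_i}}{\varphi_i}\Big)
\]
satisfy $\sigma\Omega=\Omega/(\theta-Y^q)$ and
$\sigma\omega_i=\varphi_i\omega_i$. Hence $\Omega_i=\omega_i\Omega^{n_i}$
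satisfies $\sigma\Omega_i=\Phi_{(i)}\Omega_i$. The power $\Omega^{q-1}$ lies
in $\bF[\theta][[1/Y]]$, and its value at $Y=\theta$ is $\tpi^{1-q}$.

\begin{lemma}
\label{indep:lemma}
\textup{(i)} If a vector $u$ over $\Ci((T))$ satisfies $\sigma u=Mu$ for an
invertible matrix $M$ over $\Ci$, then $u$ is constant.

\textup{(ii)} The series $\Omega$ is transcendental over $\Ci(Y)$.

\textup{(iii)} The field $\cK_0=\Ci(Y,\omega_1,\dots,\omega_m)$ is a Kummer
extension of\/ $\Ci(Y)$. If $\chi_i\ne\chi_{i'}$, then
$(\omega_i/\omega_{i'})^{p^e}\notin\Ci(Y)$ for all $e\ge0$.
\end{lemma}

\begin{proof}
(i) A non-zero solution has order $0$ in $T$, because $\sigma$ multiplies
orders by $q$. Since $u-u(0)$ is also a solution, it vanishes.

(ii) Suppose that $\Omega$ is algebraic of degree $d$. The constant term $R$
of its monic minimal polynomial then satisfies
$\sigma R=R/(\theta-Y^q)^d$. For $j\in\bZ$, let $o_j$ be the order of $R$ at
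$\theta^{q^j}$. By \eqref{not:eq:ord}, we have $o_j=qo_{j+1}$ for $j\ne-1$,
and $o_{-1}=qo_0+qd$. As $o_j=0$ for large $|j|$, all $o_j$ vanish, and we
get the absurd conclusion $d=0$.

(iii) If $\varphi_i$ has coefficients in $\bF_{q^e}$, then
$\omega_i^{q^e}=\sigma^e\omega_i$, so $\omega_i^{q^e-1}\in\Ci(Y)$. This gives
the first assertion. By separability, if a $p^e$-th power of
$R=\omega_i/\omega_{i'}$ is rational, then so is $R$. From
$\sigma R/R=\varphi_i/\varphi_{i'}$ and \eqref{not:eq:ord}, we then get
\[
 \epsilon_{\chi_i}(c)-\epsilon_{\chi_{i'}}(c)=(q^{d}-1)\ord_c(R)
\]
for each $c\in\bF$, where $d=[\bF_q(c):\bF_q]$. By \eqref{not:eq:char}, both
sides vanish, and so $\chi_i=\chi_{i'}$.
\end{proof}

The next proof adapts to characteristic $p$ a classical argument for first
order Mahler equations, which goes back to Kubota \cite{Ku} (see also
\cite[Chapter 3]{Ni}).

\begin{prop}
\label{indep:prop}
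The series $\Omega$ and $\partial^jf_i(z_i,Y)$, for $1\le i\le m$ and
$0\le j<h$, are algebraically independent over $\Ci(Y)$.
\end{prop}

\begin{proof}
Put $\cK=\cK_0(\Omega)$ and $g_{i,j}=\Omega_i\,\partial^jf_i(z_i,Y)$. It
suffices to show that the $g_{i,j}$ are algebraically independent over $\cK$.
By \eqref{not:eq:mahler}, the vector $g=(g_{i,j})$ satisfies
$g=G+M\sigma g$, where $G_{i,j}=\Omega_i\,\partial^jH_i(z_i,Y)\in\cK$ and $M$
is the invertible constant matrix given by
\[
 (MU)_{i,j}=z_iU_{i,j}+U_{i,j-1}\qquad(U_{i,-1}=0).
\]
Order the monomials in $U$ by degree and then lexicographically, with
$U_{i,j}>U_{i,j-1}$. Suppose that there are non-zero $P\in\cK[U]$ with
$P(g)=0$, and choose a monic one whose leading monomial is least. Write
$P^\sigma$ for the result of applying $\sigma$ to its coefficients. The
polynomial $P^\sigma(M^{-1}(U-G))$ vanishes at $g$ and has the same leading
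monomial as $P$. So it equals $\kappa^{-1}P(U)$ for some $\kappa\in\Ci^*$.

Put $Q(V)=P(g+V)$. We have $Q^\sigma(V)=\kappa^{-1}Q(MV)$. By Lemma
\ref{indep:lemma}(i), the coefficients of $Q$ are constant, and so
$Q(MV)=\kappa Q(V)$. The coefficient of any non-constant monomial in $V$ in
$P(U+V)-Q(V)$ is an element of $\cK[U]$ which vanishes at $g$ and has smaller
degree than $P$. It is therefore zero. Thus $P(U+V)=P(U)+Q(V)$, which means
that $P=P(0)+Q$ and that $Q$ is additive:
\[
 Q=\sum c_{i,j,e}V_{i,j}^{p^e}\neq0 .
\]
The relation $Q(MV)=\kappa Q(V)$ reads
$c_{i,j+1,e}=(\kappa-z_i^{p^e})\,c_{i,j,e}$, with $c_{i,h,e}=0$. Considering
the largest $j$ with $c_{i,j,e}\ne0$, we see that $c_{i,j,e}\neq0$ implies
$z_i^{p^e}=\kappa$ and $j=0$. In particular $\kappa\neq1$. The element
$\eta=Q(g)=-P(0)$ of $\cK$ satisfies
\begin{equation}
\label{indep:eq}
 \eta=\sum_{i,e}c_{i,0,e}\big(H_i(z_i,Y)\,\Omega_i\big)^{p^e}+\kappa\,\sigma\eta .
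\end{equation}

The lines $\Ci(Y)\Omega_i^{p^e}$ which occur in this sum are distinct.
Indeed, if the lines of $(i,e)$ and $(i',e')$ coincide, then
$n_ip^e=n_{i'}p^{e'}$ by Lemma \ref{indep:lemma}(ii). As $p\nmid n_in_{i'}$,
this gives $e=e'$ and $n_i=n_{i'}$. Then $z_i=z_{i'}$, because both have
$p^e$-th power $\kappa$, and $\chi_i=\chi_{i'}$ by Lemma
\ref{indep:lemma}(iii). So $i=i'$.

By Kummer theory, $\cK_0$ is the direct sum of the distinct $\Ci(Y)$-lines
spanned by monomials in the $\omega_i$, and $\sigma$ preserves each of them.
Expanding elements of $\cK$ as Laurent series in $\Omega$ over $\cK_0$, we
thus obtain a projection from $\cK$ onto $\Ci(Y)\Omega_i^{p^e}$ which
commutes with $\sigma$. Fix $(i,e)$ with $c=c_{i,0,e}\ne0$ and apply this
projection to \eqref{indep:eq}. We get $R\in\Ci(Y)$ such that
$u=R\,\Omega_i^{p^e}$ solves
\[
 u=c\,\big(H_i(z_i,Y)\,\Omega_i\big)^{p^e}+\kappa\,\sigma u .
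\]
Another solution is $c\,g_{i,0}^{p^e}$. Their difference is constant by Lemma
\ref{indep:lemma}(i), hence zero since $\kappa\ne1$. Thus
$c\,f_i(z_i,Y)^{p^e}=R$. A rational function which is a $p$-th power in
$\Ci((1/Y))$ has zero derivative, so it is a $p$-th power in $\Ci(Y)$.
Therefore $f_i(z_i,Y)$ is rational, contrary to Lemma \ref{not:lemma2}.
\end{proof}

\section{Multiplicity estimates}
\label{sec:mult}

From now on, we put $X=1/Y$, $\uZ=(Z_1,\dots,Z_m)$, $\uz=(z_1,\dots,z_m)$ and
$r=mh+2$. We form the column vector $F=(F_0,\dots,F_r)$ over
$\bF[\theta,\uZ][[X]]$ whose entries are $F_0=1$ and the series
\[
 X,\qquad \Omega^{q-1},\qquad X^{c_0}\partial^jf_i(Z_i,Y)
 \quad(1\le i\le m,\ 0\le j<h),
\]
where $c_0$ is large enough for Lemma \ref{not:lemma1}(ii) to hold for each
$i$. Let $\Delta\in\bF[\uZ]$ be the product of all $Z_i(Z_i-1)$ and of the
differences $Z_i-Z_{i'}$ with $i<i'$ and
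$(\chi_i,n_i)=(\chi_{i'},n_{i'})$. Then $\Delta(\uz)\ne0$, and the preceding
sections give the following three properties.
\begin{itemize}
\item[(a)] The coefficients of $X^j$ in $F$ have degree $O(j+1)$ in $\theta$
and $O(\log(j+2))$ in $\uZ$.
\item[(b)] We have $b\,\sigma F=BF$, where $b$ and the entries of the matrix
$B$ lie in $\bF[\theta,\uZ,X]$, and $b$ is the product of a monomial in $\uZ$
and a non-zero element of $\bF[\theta,X]$.
\item[(c)] For each $\uz'\in\Ci^m$ with $\Delta(\uz')\ne0$, the series
$F_1(\uz',X),\dots,F_r(\uz',X)$ are algebraically independent over $\Ci$.
\end{itemize}
Iterating (b), we get
\begin{equation}
\label{mult:eq:iter}
 b_k\,\sigma^kF=B_kF,\quad\text{where}\quad
 b_k=\prod_{j<k}\sigma^jb,\quad B_k=\sigma^{k-1}B\cdots\sigma B\cdot B .
\end{equation}
Both $b_k$ and $B_k$ have degree $O(q^k)$ in $X$ and $O(k)$ in
$(\theta,\uZ)$. For a polynomial $P$ in $r$ variables, we abbreviate
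$P(F_1,\dots,F_r)$ to $P(F)$. The letter $D$ denotes a large integer.

For a fixed Mahler system, estimates sharper than the next one are known
\cite{Be,Ni}. What matters here is that $c_1$ does not depend on $\uz'$, so
we include a proof.

\begin{lemma}
\label{mult:lemma}
There is an integer $c_1$ such that $\ord_{X=0}P(F(\uz',X))\le D^{c_1}$ for
each $D\ge2$, each non-zero $P$ over $\Ci$ of degree at most $D$, and each
$\uz'\in\Ci^m$ with $\Delta(\uz')\ne0$.
\end{lemma}

\begin{proof}
Specialize $\uZ$ to $\uz'$ throughout. By (c), the series $E=P(F)$ is
non-zero. Let $N$ be the least positive integer with $2^N>(ND+1)^r$, so that
$N=O(\log D)$. For $I\subseteq\{0,\dots,N-1\}$, put
$E_I=\prod_{k\in I}\sigma^kE$. By \eqref{mult:eq:iter}, each product
$E_I\prod_{k<N}b_k^D$ is a polynomial of degree at most $ND$ in
$F_1,\dots,F_r$, with coefficients in $\Ci[X]$ of degree $O(Dq^N)$. There are
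more sets $I$ than monomials. So Cramer's rule gives a non-trivial relation
$\sum_Ia_IE_I=0$ with $a_I\in\Ci[X]$ of degree
$O((ND+1)^rDq^N)=D^{O(1)}$. Two of its non-zero terms must have the same
order at $0$. As $\ord E_I=(\ord E)\sum_{k\in I}q^k$ and these sums are
distinct integers, we conclude that $\ord E\le\max_I\deg a_I$.
\end{proof}

Put $J=D^{c_1}$. By (a), the coefficient of $X^j$ in a monomial of degree at
most $D$ in $F_1,\dots,F_r$ has
\begin{equation}
\label{mult:eq:coeff}
 \begin{gathered}
 \text{degree } O(j+D)\ \text{in } (\theta,\uZ),\\
 \text{degree } O(D\log(j+2))\ \text{in } \uZ .
 \end{gathered}
\end{equation}
From this point on, implied constants may depend on $\uz$, but never on $D$.

We turn Lemma \ref{mult:lemma} into a bound for valuations by means of two
standard results. Let $g_1,\dots,g_l$ be polynomials of degree at most
$d$ in $N$ variables over $\bF$, with $d\ge4$, and let $V$ be their set of
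common zeros. Then $V$ has at most $d^N$ irreducible components, by
B\'ezout's inequality \cite{He}. Moreover, if $g$ vanishes on $V$, then
$g^e=\sum a_ig_i$ with $e\le d^N$ and $\deg(a_ig_i)\le(1+\deg g)d^N$, by
Koll\'ar's effective Nullstellensatz \cite[Corollary 1.7]{Ko}.

\begin{prop}
\label{mult:prop}
There is a constant $c_2$ with the following property. If $P$ is a non-zero
polynomial over $\Ci$ of degree at most $D$ and if
$P(F(\uz,X))=\sum_je_jX^j$, then
\[
 \min_{0\le j\le J}v(e_j)\le v(P)+D^{c_2}.
\]
\end{prop}

\begin{proof}
Let $\ell=\binom{D+r}{r}$. Consider the matrix over $\bF[\theta,\uZ]$ whose
$\ell$ columns list the coefficients of $1,X,\dots,X^J$ in the monomials of
degree at most $D$ in $F_1,\dots,F_r$. Its minors of order $\ell$, say
$g_1,\dots,g_l$, have degree $D^{O(1)}$. By Lemma \ref{mult:lemma}, they have
no common zero $(\theta,\uz')$ with $\uz'\in\Ci^m$ and $\Delta(\uz')\neq0$.

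Regard $\theta$ as a coordinate on $\bF^{m+1}$, and let $V$ be the set of
common zeros of the $g_i$. If $\theta$ is not constant on a component of $V$,
then the function field of that component embeds in $\Ci$ over
$\bF(\theta)$, and so $\Delta$ vanishes on the component. Hence there is a
non-zero $g\in\bF[\theta]$ of degree $D^{O(1)}$ such that $g\Delta$ vanishes
on $V$. It follows that $(g\Delta)^e=\sum a_ig_i$, where $e$ and the degrees
of the $a_i$ are $D^{O(1)}$.

Now evaluate at $\uz$. We have $v(g)\le0$ and $\Delta(\uz)\ne0$, and a
polynomial of degree $d$ in $\bF[\theta,\uZ]$ has valuation at least $-O(d)$
at $\uz$. Thus $v(g_i(\uz))\le D^{O(1)}$ for some $i$. By Cramer's rule, the
product of $g_i(\uz)$ with any coefficient of $P$ is a linear combination of
$e_0,\dots,e_J$ with coefficients of valuation at least $-D^{O(1)}$. The
result follows.
\end{proof}

\section{Construction of auxiliary polynomials}
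\label{sec:cons}

For $a\in\bF[\theta,\uZ]$, we write $v(a)$ for the valuation of $a(\uz)$. By
\eqref{mult:eq:coeff}, we can choose integers $D_1=O(J+D)$ and
$D_2=O(D\log D)$ such that the entries of the matrix in the last proof lie in
$\cB(1)$. Here $\cB(\rho)$ denotes the $\bF$-span of the monomials
$\theta^i\uZ^\mu$ whose \emph{weight} $i/D_1+|\mu|/D_2$ is at most $\rho$.

Fix $\Lambda=D^{c_3}$, with $c_3$ so large that
\begin{equation}
\label{cons:eq:Lambda}
 \Lambda\ge\max\{8q(J+1),\,D^{c_2},\,D_1\}
 \et v(a)\ge-\Lambda\ \text{ for all } a\in\cB(2).
\end{equation}
The next lemma plays the role of Liouville's inequality. It holds whatever
the Diophantine properties of $\uz$.

\begin{lemma}
\label{cons:lemma1}
There exists $W\ge\Lambda$ with $\log W=O((\log D)^2)$ such that no
$a\in\cB(2)$ satisfies $W\le v(a)<\Lambda W$.
\end{lemma}

\begin{proof}
Suppose that, for $i=1,\dots,N$, there is $a_i\in\cB(2)$ with
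$\Lambda^{2i-1}\le v(a_i)<\Lambda^{2i}$. Then $v(a_{i+1})>2v(a_i)$, so the
$2^N$ products of distinct $a_i$ have distinct valuations. They are therefore
linearly independent elements of $\cB(2N)$, and
$2^N\le(2ND_1+1)(2ND_2+1)^m$. This implies $N=O(\log D)$. So
$W=\Lambda^{2i-1}$ is suitable for some $i=O(\log D)$.
\end{proof}

Fix such a $W$ and form the $\bF$-vector space
\[
 \cN=\{a\in\cB(2)\,;\ v(a)\ge W\}=\{a\in\cB(2)\,;\ v(a)\ge\Lambda W\}.
\]

\begin{lemma}
\label{cons:lemma2}
There is a non-zero subspace $\cU$ of $\cB(1)$ such that $\cU\cap\cN=0$ and
$\dim(\cB(2)/\cN)\le2^{m+1}\dim\cU$.
\end{lemma}

\begin{proof}
Order the monomials by weight and then lexicographically. Let $\cS$ be the
set of monomials of $\cB(2)$ which are not the leading monomial of an element
of $\cN$. Then $1\in\cS$, and $\cS$ is a basis of a complement of $\cN$ in
$\cB(2)$. If a monomial multiple of an element of $\cN$ lies in $\cB(2)$,
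then it has valuation at least $\Lambda W-\Lambda\ge W$, so it lies in $\cN$.
Hence every divisor of an element of $\cS$ belongs to $\cS$. Halving all
exponents and rounding down thus maps $\cS$ into $\cS\cap\cB(1)$, with fibres
of size at most $2^{m+1}$. We take for $\cU$ the span of $\cS\cap\cB(1)$.
\end{proof}

Let $\cP$ be the $\bF$-vector space of polynomials in $r$ variables, of
degree at most $D$, with coefficients in $\cU$. Let $k$ be the least integer
with $q^k\ge8W$, and put $Q=q^k$. Then $k=O((\log D)^2)$ and, for large $D$,
property (a) shows that $F(\uz,X)$ converges at $X=\theta^{-Q}$.

\begin{prop}
\label{cons:prop}
If $D$ is large, there are at least $2^{-m-1}\binom{D+r}{r}$ integers $j$ for
which some $P_j\in\cP$, specialized at $\uz$, satisfies
\[
 \big|v\big(P_j(F(\uz,\theta^{-Q}))\big)-jQ\big|\le Q/8 .
\]
\end{prop}

\begin{proof}
For $P\in\cP$, write $P(F)=\sum_je_j(P)X^j$. We have $e_j(P)\in\cB(2)$ for
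$j\le J$. For $0\le j\le J+1$, put
\[
 \cP_j=\{P\in\cP\,;\ e_i(P)\in\cN\ \text{for all } i<j\}.
\]
A non-zero $P\in\cP$ has a coefficient of valuation less than $W$. By
Proposition \ref{mult:prop}, some $j\le J$ then satisfies
$v(e_j(P))<W+D^{c_2}\le\Lambda W$, and so $e_j(P)\notin\cN$. Thus
$\cP_{J+1}=0$. Each quotient $\cP_j/\cP_{j+1}$ embeds in $\cB(2)/\cN$, while
$\cP_0=\cP$ has dimension $\binom{D+r}{r}\dim\cU$. By Lemma
\ref{cons:lemma2}, we deduce that $\cP_j\ne\cP_{j+1}$ for at least
$2^{-m-1}\binom{D+r}{r}$ indices $j\le J$.

For such an index, choose $P_j\in\cP_j\setminus\cP_{j+1}$. Let
$v_i=v(e_i(P_j))+iQ$ be the valuation of the $i$-th term of the series at
$X=\theta^{-Q}$. We have $jQ-\Lambda\le v_j<jQ+W$, so $|v_j-jQ|\le Q/8$. For
$i<j$, we find
\[
 v_i\ge\Lambda W\ge8q(J+1)W\ge(J+1)Q>v_j .
\]
For $i>j$, the estimates \eqref{mult:eq:coeff} and \eqref{cons:eq:Lambda}
give $v_i\ge iQ-\Lambda-c(i+D)$ for a constant $c$. If $c_3$ is large enough,
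we have $c(J+1+D)\le\Lambda$, and the right hand side increases with $i$.
Hence $v_i\ge(j+1)Q-2\Lambda>v_j$. The $j$-th term therefore dominates all
the others.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Let $t$ be the transcendence degree over $K$ of the field generated by the
numbers \eqref{intro:eq:numbers}. We must show that $t\ge r-1$. To this end,
we bound the dimension of one $\bF$-vector space from below and from above.

Fix $k_0$ so large that, for each $k\ge k_0$, the series $F(\uz,X)$ converges
at $X=\theta^{-q^k}$, the polynomial $b(\uz,X)$ does not vanish there, and
Lemma \ref{not:lemma1}(iii) applies. Put $x_0=\theta^{-q^{k_0}}$ and
$\xi=F(\uz,x_0)$. The value of $\Omega^{q-1}$ at $x_0$ lies in
$K\tpi^{1-q}$. So, by that lemma, the tuple $y=(\uz,\xi)$ generates a field
of transcendence degree $t'\le t$ over $\bF(\theta)$.

Take $D$ large, with $k$, $Q$ and the $P_j$ as in Section \ref{sec:cons}, and
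consider the numbers
\begin{equation}
\label{proof:eq1}
 \theta^{i}P_j\big(F(\uz,\theta^{-Q})\big)\qquad(0\le i<Q/2).
\end{equation}
The valuation of such a number lies in the interval $(jQ-5Q/8,\ jQ+Q/8]$.
These intervals are disjoint for distinct $j$, and distinct $i$ give distinct
valuations for a fixed $j$. So the numbers \eqref{proof:eq1} are linearly
independent over $\bF$. By Proposition \ref{cons:prop}, they span a space of
dimension at least $c\,D^rQ$, for a constant $c>0$.

On the other hand, \eqref{mult:eq:iter} gives
\[
 b_{k-k_0}(\uz,x_0)\,F(\uz,\theta^{-Q})=B_{k-k_0}(\uz,x_0)\,\xi ,
\]
and the scalar on the left is non-zero. Multiply all the numbers
\eqref{proof:eq1} by the $D$-th power of this scalar and by one and the same
power $\theta^{O(DQ)}$. Since $D_1\le Q$, they become polynomials in $\theta$
and $y$ over $\bF$, of degree at most $N_1$ in $\theta$ and at most $N_2$ in
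$y$, where
\[
 N_2=D_2+O(Dk)=O(D(\log D)^2)\et N_2\le N_1=O(DQ).
\]

The space of all such polynomial values has dimension $O(N_1N_2^{t'})$. To
see this, choose a transcendence basis $u$ of $\bF(\theta,y)$ over
$\bF(\theta)$, and a basis $\beta_1=1,\beta_2,\dots,\beta_e$ of
$\bF(\theta,y)$ over $\bF(\theta,u)$. There is a non-zero
$a\in\bF[\theta,u]$ such that, for each coordinate $y_i$, multiplication by
$ay_i$ has a matrix with entries in $\bF[\theta,u]$. Multiplication by
$a^{N_2}$ then maps our space injectively into the set of linear combinations
of the $\beta_l$ whose coefficients are polynomials of degree $O(N_1)$ in
$\theta$ and $O(N_2)$ in $u$.

Comparing the two bounds, we obtain
\[
 D^rQ=O\big(DQ\,(D(\log D)^2)^{t'}\big).
\]
The factor $Q$ cancels and, letting $D$ tend to infinity, we find
$r\le t'+1$. Hence $t\ge r-1=mh+1$, and Theorem \ref{intro:thm} is proved.
\qed

\end{document}
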